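\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jt}[1]{\mathsf{#1}}
\newcommand{\mob}{\operatorname{mob}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Col}{\mathrm{Col}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{The Generic Mobility of Spatial Linkages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an exact combinatorial formula for the number of degrees of freedom of a
generic linkage in 3-space built with any mixture of the six lower pairs: hinges,
sliders, screws, cylindrical joints, ball joints and planar joints. The formula is a
maximum over two nested partitions of the links. It also tells which links move
together and which links turn together. We then show that the positions with $k$
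additional first-order motions have codimension at least $k$. In consequence, spatial
Assur groups have a combinatorial characterization, and their typical singular
positions carry exactly one self-stress and one motion. The case of ball joints proves
the body--pin conjecture.
\end{abstract}

\section{Introduction}

Servatius, Shai and Whiteley~\cite{SSW1,SSW2} gave a mathematical account of Assur
graphs, the minimal pieces into which engineers decompose a plane linkage, and of their
singular positions. Their theory rests on Laman's count, which says when a generic plane
linkage can move. They close~\cite{SSW2} by raising the extension to structures of rigid
bodies in 3-space. The decomposition does extend, once a structure is known to be
isostatic~\cite{ShSlW}. What has been missing for spatial linkages is the count.

The count used in practice is that of Chebychev, Gr\"ubler and Kutzbach. If the links
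form a set $L$ and joint $e$ removes $\kappa(e)$ freedoms, it predicts the mobility
\begin{equation}\label{CGK}
6(|L|-1)-\sum_e \kappa(e).
\end{equation}
This prediction can be wrong even when the joints are placed at random. A loop of four
sliders moves with one degree of freedom, although (\ref{CGK}) gives $-2$. Two links
joined by two ball joints form a hinge, although (\ref{CGK}) gives $0$. Many corrections
have been proposed; see Gogu~\cite{Gogu} for a survey, and M\"uller~\cite{Muller} for the
generic point of view.

In this paper we determine the generic mobility of every linkage whose joints are lower
pairs (\S3, Theorem~\ref{main}). There are exactly three reasons for (\ref{CGK}) to
fail. Some links may move as one body. Some links may share an angular velocity.
Finally, a cycle of joints may alternate between two such groups of links, and then one
of its constraints is redundant. The same proof controls the singular positions, and it
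gives a count for Assur groups and for the effect of a driver (\S4).

Several cases were known. Tay~\cite{Tay84,Tay89} and Whiteley~\cite{Wh88} settled bodies
joined by bars and hinges, where only the first reason occurs. Haller et
al.~\cite{Haller} introduced nested counts for angular constraints. Lee-St.~John and
Sidman~\cite{LS} characterized generic body-and-cad frameworks, with point-to-point
coincidences, that is ball joints, left out. Jackson and Owen~\cite{JO} solved the
related problem for points and lines in the plane. For ball joints alone there is a
conjectured formula, the \emph{body--pin conjecture} (see~\cite{KT}). Jackson, Jord\'an
and Vill\'anyi~\cite{JJV} recently proved its analogue in the $C^1_2$-cofactor matroid.
We obtain the conjecture itself in \S4.3.

Our method is a dimension count. We fix a motion and ask which positions of the joints
allow it. This leads to a question about stress matrices of low rank, which we answer
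with the linear form of Kneser's addition theorem.

\section{Preliminaries}

We first set up the first-order theory of linkages and define the count. We then quote
the two results from linear algebra on which the proof depends.

\subsection{Linkages and the constraint matrix}

A \emph{twist} is a pair $m=(\omega,v)\in\Reals^3\times\Reals^3$. It gives the point $x$
the velocity $\omega\times x+v$. It is a \emph{translation} if $\omega=0$.

A \emph{linkage} is a multigraph $G=(L,J)$ without loops. Its vertices are the
\emph{links} and its edges are the \emph{joints}. Each joint has one of the six types
below, and allows a space $U_e$ of relative twists. This space depends on a direction
$a\neq0$, a point $p$ and a pitch $h$. We write $\kappa(e)$ for the codimension of $U_e$,
and $\kappa_0(e)$ for the codimension, among all translations, of the translations
in~$U_e$.

\begin{center}
\begin{tabular}{llllcc}
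 & type & parameters & $U_e$ & $\kappa$ & $\kappa_0$\\ \hline
$\jt R$ & hinge & $a,p$ & $\langle(a,p\times a)\rangle$ & 5 & 3\\
$\jt P$ & slider & $a$ & $\langle(0,a)\rangle$ & 5 & 2\\
$\jt H$ & screw & $a,p,h$ & $\langle(a,p\times a+ha)\rangle$ & 5 & 3\\
$\jt C$ & cylindrical & $a,p$ & $\langle(a,p\times a),(0,a)\rangle$ & 4 & 2\\
$\jt S$ & ball & $p$ & $\{(\omega,v): v=p\times\omega\}$ & 3 & 3\\
$\jt E$ & planar & $a$ & $\{(\omega,v):\omega\times a=0,\ v\cdot a=0\}$ & 3 & 1
\end{tabular}
\end{center}

We call joints of types $\jt R$, $\jt S$ and $\jt E$ \emph{pivots}. Every twist allowed
by a pivot satisfies $\omega\cdot v=0$.

A \emph{position} $\theta$ is a choice of parameters for all the joints. The positions
form an open subset $\Theta$ of a real vector space. A \emph{first-order motion} assigns
a twist $m_u$ to each link so that
\begin{equation}\label{motion}
m_e=(\omega_e,v_e):=m_u-m_w\in U_e\qquad\text{for each joint } e=uw .
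\end{equation}
The \emph{constraint matrix} of this system has $\kappa(e)$ rows for each joint. Its
kernel is the space $M(\theta)$ of motions, and its row dependencies are the
\emph{self-stresses}. The \emph{mobility} is $\mob(G,\theta)=\dim M(\theta)-6$.

A position is \emph{generic} if its parameters are algebraically independent over
$\mathbb Q$. The mobility takes its least value at generic positions, and we call this
value $\mob(G)$. A position with larger mobility is \emph{singular}.

At a non-singular position $\mob(G)$ also counts finite motions, by the argument of
Asimow and Roth~\cite{AR}. Indeed, each joint allows a subgroup $H_e$ of $SE(3)$, written
in a frame $f_e$ at the joint. Consider the map
\[
(g_u,\,f_e,\,h_e)\longmapsto (g_u^{-1}f_e,\ g_w^{-1}f_eh_e)_{e=uw},
\qquad g_u,f_e\in SE(3),\ h_e\in H_e .
\]
A fibre consists of all assemblies of links with given shapes. The kernel of the
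derivative is $M(\theta)$, so the rank is constant near a non-singular position. The fibre
is there a manifold of dimension $\mob(G)+6$.

\subsection{Nested partitions and alternating cycles}

A \emph{nested pair} $(\cP,\cQ)$ consists of two partitions of $L$, with $\cP$ refining
$\cQ$. A motion \emph{respects} the pair if $m$ is constant on each class of $\cP$ and
$\omega$ is constant on each class of $\cQ$. A joint is \emph{turning} if its ends lie in
different classes of $\cQ$. It is \emph{sliding} if they lie in the same class of $\cQ$
but in different classes of $\cP$.

Contract each class of $\cP$ to a vertex. An \emph{alternating cycle} is then a cycle of
turning pivots which all join the same two classes of $\cQ$. Cycles of length two are
included. A \emph{pivot forest} is a maximal set of turning pivots with no alternating
cycle. Every pivot forest omits the same number $\gamma(\cP,\cQ)$ of turning pivots. Our
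count is
\begin{equation}\label{count}
\mu(\cP,\cQ)=3|\cP|+3|\cQ|-6-\sum_{e\text{ turning}}\kappa(e)
-\sum_{e\text{ sliding}}\kappa_0(e)+\gamma(\cP,\cQ).
\end{equation}
For a set $F$ of joints, let $\rho_\cP(F)$ and $\rho_\cQ(F)$ be the sizes of its spanning
forests after contracting the classes of $\cP$ and of $\cQ$, and put
\[
\lambda(F)=|F|-\rho_\cP(F)-\rho_\cQ(F).
\]

When both partitions consist of single links, $\mu$ is the classical count (\ref{CGK})
plus $\gamma$. Here are three examples in which other pairs do better.
\begin{enumerate}
\item For a loop of four sliders, let $\cP$ consist of single links and let $\cQ$ have one
class. Then $\mu=1$.
\item Join two links by seven rods, each with a ball joint at both ends. The classical
count is $6$. Merging the two links in both partitions creates seven alternating cycles,
and $\mu=7$. Each rod spins.
\item Take two chains of three sliders. Join each end link of the first chain to each end
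link of the second by a ball joint. The classical count is $0$. Let $\cP$ consist of
single links and let $\cQ$ consist of the two chains. The four ball joints form an
alternating cycle, and $\mu=1$. If their centres are $p_1,\dots,p_4$ in cyclic order, one
chain turns against the other about the direction $p_1-p_2+p_3-p_4$.
\end{enumerate}

\subsection{Products of subspaces and generic hyperplanes}

For subspaces $A,B\subseteq\C^E$, let $AB$ be the span of the coordinatewise products
$ab$, with $a\in A$ and $b\in B$. A subspace has \emph{full support} if no coordinate
vanishes identically on it. It is \emph{connected} if it is not the direct sum of its
restrictions to the two sides of a non-trivial partition of $E$. Every subspace is the
direct sum of its restrictions to its connected components.

\begin{theorem}[Linear Kneser theorem; Mirandola and Z\'emor~\cite{MZ}]\label{kneser}
If $A,B\subseteq\C^E$ have full support and $AB$ is connected, then
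$\dim AB\geq\dim A+\dim B-1$.
\end{theorem}

\begin{theorem}[Lov\'asz~\cite{Lov}]\label{lovasz}
Let $\ell_e$, $e\in F$, be two-dimensional subspaces of a complex vector space, and let
$H$ be a generic hyperplane. Then
\[
\dim\sum_{e\in F}(\ell_e\cap H)=\min\sum_k\Big(\dim\sum_{e\in F_k}\ell_e-1\Big),
\]
where the minimum is over all partitions $\{F_k\}$ of $F$.
\end{theorem}

An optimal partition splits the span of the lines $\ell_e\cap H$ into a direct sum. So if
these lines form a connected matroid, they span all of $(\sum_e\ell_e)\cap H$. This is the
form we use.

\section{The Mobility of Generic Linkages}

We show that $\mob(G)$ is the largest of the numbers $\mu(\cP,\cQ)$. One inequality holds
at every position. The other occupies \S\S3.2--3.4.

\subsection{A lower bound from partitions}

\begin{theorem}\label{lower}
Let $\theta$ be any position, $(\cP,\cQ)$ a nested pair, and $F$ a subset of a pivot
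forest. The motions which respect $(\cP,\cQ)$ and have $m_e=0$ for all $e\in F$ form a
space of dimension at least $6+\mu(\cP,\cQ)+3\lambda(F)$. In particular,
$\mob(G,\theta)\geq\mu(\cP,\cQ)$.
\end{theorem}

\begin{proof}
The unknowns are a vector $v$ for each class of $\cP$ and a vector $\omega$ for each class
of $\cQ$. A sliding joint gives $\kappa_0(e)$ equations, a turning joint gives
$\kappa(e)$, and the other joints give none. The joints of $F$ account for at least $3|F|$
of these equations. We replace them by the stronger system $\omega_e=v_e=0$, $e\in F$,
which has rank $3\rho_\cQ(F)+3\rho_\cP(F)$. It remains to find one redundant equation at
each turning pivot outside the forest.

Suppose first that no turning joint is planar. A pivot outside the forest closes an
alternating cycle $e_1,\dots,e_k$ whose other joints are in the forest. Direct these
joints from one class of $\cQ$ to the other, so that they have a common relative angular
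velocity $\omega$. There are signs $\epsilon_i$ with $\sum\epsilon_iv_{e_i}=0$
identically. The equations of $e_i$ imply $v_{e_i}=p_i\times\omega$, where $p_i$ is its
point. Let $b=\sum\epsilon_ip_i$, or let $b$ be any non-zero vector if this sum vanishes.
Then
\[
\sum_i\epsilon_i\,b\cdot(v_{e_i}-p_i\times\omega)=0
\]
identically. So one equation of the closing joint follows from those of the forest.

A planar joint with normal $a$ is the limit of ball joints at $ta$ as $t\to\infty$. The
dimension of the solution space cannot drop in the limit, and this gives the general case.
\end{proof}

\subsection{Stress matrices of low rank}

In this subsection and the next we work over $\C$, with a multigraph $(V,E)$ and a
partition $\cQ$ of $V$. We call the classes of $\cQ$ \emph{parts}, and write $q(u)$ for the
part containing $u$. Every edge joins two different parts and counts as a pivot. A
\emph{bundle} is the set of all edges between two given parts, and we direct all edges of a
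bundle the same way. For $e=uw$ put
\[
\partial_e=\one_u-\one_w\in\C^V,\qquad d_e=\one_{q(u)}-\one_{q(w)}\in\C^\cQ .
\]
For $z'\in\C^V$ and $z\in\C^\cQ$ we write $z'_e=z'\cdot\partial_e$ and $z_e=z\cdot d_e$.
The \emph{stress matrix} of $s\in\C^E$ is the $V\times\cQ$ matrix
\[
\Omega_s=\sum_e s_e\,\partial_e d_e^{\,T},\qquad
\Omega_s(z',z)=\sum_e s_ez'_ez_e .
\]
Let $\Row\subseteq\C^\cQ$ and $\Col\subseteq\C^V$ be its row and column spaces. We say that
$s$ is \emph{separated} if $\Row$ contains no vector $\one_Q-\one_{Q'}$ with $Q\neq Q'$,
and $\Col$ contains no vector $\one_u-\one_w$ with $u\neq w$. Among the matrices of a
given rank this is an open condition.

The following theorem is the main step. In it, $\lambda$ and alternating cycles refer to
the partition of $V$ into single vertices, together with $\cQ$.

\begin{theorem}\label{lowrank}
Assume that there is no alternating cycle. Let $X$ be an irreducible component of
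$\{s\in\C^E:\operatorname{rank}\Omega_s\leq r\}$. Suppose that a general point of $X$ has
rank $r$, is separated, and has no zero coordinate. Then
\[
\dim X\leq 3r+\lambda(E).
\]
\end{theorem}

\begin{proof}
Let $X^\circ$ be a dense open subset of $X$, consisting of smooth points on no other
component, on which all the ranks and matroids used below take their generic values. Fix
$s\in X^\circ$. Let $K=\Row^\perp$ and $K'=\Col^\perp$ be the two kernels of $\Omega_s$.
We will use the following fact several times: an irreducible family through $s$, of
matrices of rank at most $r$, lies in $X$, and its general member lies in $X^\circ$.

\medskip\noindent\emph{Step 1: the tangent space.}
The tangent space of $X$ at $s$ is contained in
\[
T=\{y\in\C^E:\Omega_y(K',K)=0\}.
\]
This is the orthogonal complement of the product of the two spaces $\{(z_e):z\in K\}$ and
$\{(z'_e):z'\in K'\}$. Both have full support, because $s$ is separated. Let
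$E_1,\dots,E_h$ be the connected components of their product. We call these \emph{blocks}.
Then $T=\bigoplus T_i$ with $T_i\subseteq\C^{E_i}$. Since $s\in T$, each $T_i$ contains
the non-zero vector $s|_{E_i}$.

Let $A_i$ be the span of the $d_e$, $e\in E_i$, in $\C^\cQ/\Row$. Let $A'_i$ be the span
of the $\partial_e$, $e\in E_i$, in $\C^V/\Col$. Define the overlaps
\[
\varepsilon=\sum\dim A_i-\dim\sum A_i,\qquad
\varepsilon'=\sum\dim A'_i-\dim\sum A'_i .
\]
We have $\dim\sum A_i=\rho_\cQ(E)-r$ and $\dim\sum A'_i=\rho_V(E)-r$, where $\rho_V$ is the
size of a spanning forest in $(V,E)$. Theorem~\ref{kneser}, applied to each block, gives
\[
\dim X\leq|E|-\sum_i(\dim A_i+\dim A'_i-1)=\lambda(E)+2r+h-\varepsilon-\varepsilon'.
\]
It is therefore enough to prove
\begin{equation}\label{goal}
h\leq r+\varepsilon+\varepsilon'.
\end{equation}

\medskip\noindent\emph{Step 2: projective transformations.}
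Let $\pi\in\C^\cQ$ have no zero entry. We also regard $\pi$ as a function on $V$. For
$y\in\C^E$ and $e=uw$ put $y^\pi_e=y_e\pi_{q(u)}\pi_{q(w)}$. Expanding the products shows
that
\begin{equation}\label{chart}
\Omega_{y^\pi}(z'/\pi,z/\pi)=\Omega_y(z',z)
-\sum_{u\in V}z'_u\,\frac{z_{q(u)}}{\pi_{q(u)}}\,(\Omega_y\pi)_u .
\end{equation}
If $\pi\in K$, then $\Omega_{s^\pi}$ has rank $r$ and kernels $K/\pi$ and $K'/\pi$. The
constant function $1$ is in $K$ and $s^1=s$. Hence $s^\pi\in X^\circ$ for general
$\pi\in K$.

Let $Y_i$ be the set of parts met by $E_i$. We claim that
\begin{equation}\label{affine}
A_i\text{ contains the class of }\one_Q-\one_{Q'}\text{ for all }Q,Q'\in Y_i .
\end{equation}
In $K^*=\C^\cQ/\Row$, let $\ell_e$ be the plane spanned by the two parts at the ends of
$e$. The class of $d_e$ spans the intersection of $\ell_e$ with the hyperplane defined by
$1\in K$. Passing from $s$ to $s^\pi$ replaces this hyperplane by the generic one defined
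by $\pi$, and it does not change the matroid of the intersections. On $E_i$ this matroid is
connected, since a splitting of one factor would split the product. Now (\ref{affine})
follows from Theorem~\ref{lovasz}.

\medskip\noindent\emph{Step 3: free blocks.}
Call $E_i$ \emph{free} if no non-zero vector of $\Row$ is supported on $Y_i$, and
\emph{bound} otherwise. Let $E_i$ be free and $y\in T_i$. For $z'\in K'$, the vector
$\Omega_y^Tz'$ lies in $\Row$ and is supported on $Y_i$, so it is zero. Thus all columns of
$\Omega_y$ lie in $\Col$. It follows that
\begin{equation}\label{linear}
s+\bigoplus_{E_i\text{ free}}T_i\ \subseteq\ X,
\end{equation}
and that a general point of this affine space has the same $K'$ as $s$.

We claim that a free block lies in a single bundle. First take $y=s|_{E_i}$. For general
$\pi\in K$, the set $E_i$ is also a free block at $s^\pi$. So for $z'\in K'$, both
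$\Omega_y(z',\cdot)$ and $\Omega_{y^\pi}(z'/\pi,\cdot)$ vanish. By (\ref{chart}),
\[
\sum_{u\in Q}z'_u(\Omega_y\pi)_u=0\qquad\text{for every part }Q .
\]
This equation is linear in $\pi$, and $K$ restricts onto $\C^{Y_i}$. We may therefore put
$\pi=\one_{Q'}$ for any other part $Q'$. Doing so, and then exchanging $Q$ and $Q'$, we find
that $\sum y_ez'_e=0$ on the bundle between $Q$ and $Q'$.

The same argument applies at a general point $s+ty$, for any $y\in T_i$. Hence
$\sum y_ez'_e=0$ on each bundle for all $y\in T_i$, and $T_i$ is the direct sum of its
restrictions to the bundles. As $E_i$ is a connected component, the claim follows.

A free block $E_j$ thus has a single vector $d_e=d_j$, and $\dim A_j=1$. It is a forest,
because there is no alternating cycle. With $\partial y=\sum y_e\partial_e$, we have
\[
T_j=\{y\in\C^{E_j}:\partial y\in\Col\}.
\]

\medskip\noindent\emph{Step 4: counting among the parts.}
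Suppose that there are $h_1$ bound blocks and $h_0$ free blocks. Let $\varepsilon_1$ be the
overlap of the spaces $A_i$ of the bound blocks. Let $W\subseteq\C^\cQ$ be spanned by the
vectors $\one_Q-\one_{Q'}$ with $Q,Q'\in Y_i$ and $E_i$ bound. Put
$r_1=\dim(\Row\cap W)$ and $r_0=r-r_1$.

Call two bound blocks adjacent if they meet a common part. List the bound blocks one
connected group at a time, so that each block after the first in a group is adjacent to an
earlier one. If $Y_i$ contains two parts met by earlier blocks, then (\ref{affine}) shows
that $A_i$ meets the sum of the earlier spaces in a non-zero vector. This adds at least one
to $\varepsilon_1$. Otherwise, take a non-zero vector of $\Row$ supported on $Y_i$. Its
entries sum to zero, so it lies in $W$ and involves a part not met earlier. The vectors
obtained in this way are independent. Therefore
\[
h_1\leq\varepsilon_1+r_1 .
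\]

Let $B$ be a maximal set of free blocks whose vectors $d_j$ are independent modulo $W$. By
(\ref{affine}), the spaces $A_i$ of the bound blocks span the image of $W$, which has
dimension $\dim W-r_1$. All the $A_i$ together span a space of dimension $\dim W+|B|-r$.
So $\varepsilon=\varepsilon_1+h_0-|B|+r_0$, and
\[
r+\varepsilon\geq h-|B|+2r_0 .
\]
To get (\ref{goal}) we must show that $|B|\leq2r_0+\varepsilon'$.

\medskip\noindent\emph{Step 5: counting among the vertices.}
For each $j\in B$ choose a non-zero $y_j\in T_j$ with minimal support, and put
$x_j=\partial y_j\neq0$. For $B'\subseteq B$ let $\xi(B')$ be the dimension of the span of
the $x_j$, $j\in B'$.

The number $r_0$ is the rank of $\Omega_s$ with its rows read modulo $W$. This rank is no
larger at other points of $X$. By (\ref{linear}), $X$ contains the point which equals $s$
on the bound blocks, $y_j$ on the blocks of $B$, and zero elsewhere. Its matrix modulo $W$
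is $\sum_{j\in B}x_jd_j^T$, of rank $\xi(B)$. Hence $\xi(B)\leq r_0$.

Call the vertices in the support of $x_j$ the \emph{terminals} of $j$, and let $t_j$ be
their number. The support of $y_j$ is a forest, and each of its leaves is a terminal. Let
$N_j$ be spanned by the vectors $\one_u-\one_w$, where $u$ and $w$ are terminals in the same
tree of this forest. Put $n_j=\dim N_j$. Each tree has at least two terminals, so
$t_j\leq2n_j$. By the minimality of $y_j$ we have $N_j\cap\Col=\langle x_j\rangle$. Since
$s$ is separated, $n_j\geq2$. The image $\bar N_j$ of $N_j$ in $A'_j$ therefore has
dimension $n_j-1\geq1$.

Choose a maximal $B_1\subseteq B$ for which the sum of the $\bar N_j$ is direct. Each block
left out adds at least one to the overlap, so $|B|\leq|B_1|+\varepsilon'$. It remains to
show that $|B_1|\leq2\xi(B_1)$.

If not, take a minimal $B_2\subseteq B_1$ with $|B_2|>2\xi(B_2)$, and write $\xi=\xi(B_2)$.
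By minimality $|B_2|=2\xi+1$. Let $t$ be the number of vertices which are terminals of
members of $B_2$. Each of them is a terminal of at least three members, since deleting the
members at one terminal lowers $\xi$. Summing over $B_2$, we get
$3t\leq\sum t_j\leq2\sum n_j$.

The space $\sum N_j$ has dimension at most $t-1$, and it meets $\Col$ in dimension at least
$\xi$. As the sum of the $\bar N_j$ is direct, $\sum(n_j-1)\leq t-1-\xi$. Thus
\[
|B_2|\ \geq\ \sum n_j-t+1+\xi\ \geq\ \tfrac13\sum n_j+1+\xi\ \geq\ \tfrac23|B_2|+1+\xi .
\]
This gives $|B_2|\geq3\xi+3$, a contradiction. So (\ref{goal}) holds.
\end{proof}

\subsection{Extension to arbitrary graphs}

We now allow alternating cycles, and stresses which are not separated. Let $\mathcal N$ be
the variety of all $(\omega,v)\in(\C^3)^\cQ\times(\C^3)^V$ such that $\omega$ takes distinct
values on distinct parts and
\[
\omega_e\cdot v_e=0\qquad\text{for all }e\in E .
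\]
A point of $\mathcal N$ is a first-order motion $v$ of a bar framework in which all the
vertices of a part $Q$ are placed at $\omega_Q$.

\begin{theorem}\label{null}
There are a partition $\cP$ of $V$ refining $\cQ$, and a subset $F$ of a pivot forest for
$(\cP,\cQ)$, such that
\[
\dim\mathcal N\leq3|\cP|+3|\cQ|-|E|+\gamma(\cP,\cQ)+\lambda(F).
\]
\end{theorem}

\begin{proof}
For fixed $\omega$ the equations are linear in $v$. Their dependencies are the vectors $s$
with $\Omega_s\omega=0$, where $\omega$ is read as a $\cQ\times3$ matrix. Let $Z$ be the
variety of pairs $(\omega,s)$ with $\Omega_s\omega=0$ and with $\omega$ distinct on distinct
parts. Comparing the fibres over $\omega$ gives
\[
\dim\mathcal N=3|V|-|E|+\dim Z .
\]
Take a component of $Z$ of largest dimension. Let $X_1$ be the closure of its projection to
the coordinates $s$, and let $r_*$ be the generic rank on $X_1$. Then
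\[
\dim Z\leq\dim X_1+3(|\cQ|-r_*).
\]

For general $s\in X_1$, the space $\Row$ contains no difference of two parts, because
$\omega$ distinguishes them. Define $\cP$ by putting $u$ and $w$ in one class when
$\one_u-\one_w\in\Col$. Summing coordinates over the parts maps $\Col$ into $\Row$, since
the matrix $\sum s_ed_ed_e^T$ is symmetric. Hence $\cP$ refines $\cQ$.

Contract the classes of $\cP$. This takes the quotient of $\C^V$ by a subspace of $\Col$ of
dimension $|V|-|\cP|$. The contracted stress matrix therefore has rank
$r=r_*-|V|+|\cP|$, and it is separated.

Let $F_0$ be a pivot forest for $(\cP,\cQ)$. For an edge outside $F_0$, the contracted
matrix $\partial_ed_e^T$ is a combination of those on its alternating cycle. So there is a
linear map $\C^E\to\C^{F_0}$ which preserves the contracted stress matrix and has a kernel
of dimension $\gamma(\cP,\cQ)$.

Let $X$ be a component of the locus of rank at most $r$ in $\C^{F_0}$ which contains the
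image of $X_1$. Its general point has rank $r$ and is separated. Let $F$ be the support of
that point. Then $X$ is also a component of the locus in $\C^F$, and Theorem~\ref{lowrank}
gives
\[
\dim X_1\leq\gamma(\cP,\cQ)+\dim X\leq\gamma(\cP,\cQ)+3r+\lambda(F).
\]
The three displayed relations combine to give the bound.
\end{proof}

\subsection{The mobility formula}

We return to real linkages. Let
\[
I=\{(\theta,m):\theta\in\Theta,\ m\in M(\theta)\}.
\]
Dimensions of real sets are taken in the semialgebraic sense. At a generic position, say
that two links \emph{move together} if they have the same twist in every motion. Say that
they \emph{turn together} if they have the same angular velocity in every motion. These
relations do not depend on the generic position, and they define a nested pair
$(\cP_G,\cQ_G)$.

\begin{theorem}\label{main}
For every linkage $G$:
\begin{enumerate}
\item $\mob(G)=\max\mu(\cP,\cQ)$, the maximum being taken over all nested pairs;
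\item $(\cP_G,\cQ_G)$ attains the maximum, and every pair which attains it refines
$(\cP_G,\cQ_G)$ in both partitions;
\item $\dim I=\dim\Theta+6+\mob(G)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each motion $m$ determines a nested pair $(\cP_0,\cQ)$, by equality of twists and equality
of angular velocities. This divides $I$ into finitely many sets $I(\cP_0,\cQ)$. Fix one
which is not empty, and project it to the coordinates $m$.

For a given $m$, condition (\ref{motion}) restricts the parameters of each joint separately.
\begin{itemize}
\item At a sliding joint, $m_e$ is a non-zero translation. The type is $\jt P$, $\jt C$ or
$\jt E$. The direction $a$ is confined to codimension $2$, $2$ or $1$, which is
$\kappa_0(e)$.
\item At a turning joint $\omega_e\neq0$, so the type is not $\jt P$. For $\jt C$ the axis is
determined, and for $\jt H$ so is the pitch. The codimension is $4$ or $5$, which is
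$\kappa(e)$.
\item At a turning pivot, $m_e$ is a rotation about a line. A hinge must have this line as
its axis, a ball joint must lie on it, and a planar joint must be normal to it. The
codimension is $4$, $2$ or $2$, which is $\kappa(e)-1$.
\end{itemize}
Let $E$ be the set of turning pivots. The image of the projection lies in the real points of
the variety $\mathcal N$ for the graph with vertex set $\cP_0$, edge set $E$ and parts
$\cQ$. Hence
\[
\dim I(\cP_0,\cQ)\leq\dim\Theta+\dim\mathcal N+|E|
-\sum_{e\text{ turning}}\kappa(e)-\sum_{e\text{ sliding}}\kappa_0(e).
\]
Apply Theorem~\ref{null}. It gives a partition $\cP$ between $\cP_0$ and $\cQ$, and a set
$F$. Passing from $\cP_0$ to $\cP$ keeps the turning joints and can only remove sliding
joints. Therefore
\begin{equation}\label{stratum}
\dim I(\cP_0,\cQ)\leq\dim\Theta+6+\mu(\cP,\cQ)+\lambda(F).
\end{equation}
Theorem~\ref{lower}, applied to $F$ and to the empty set, gives
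\begin{equation}\label{back}
\mu(\cP,\cQ)+3\max\{\lambda(F),0\}\leq\mob(G).
\end{equation}
So every piece of $I$ has dimension at most $\dim\Theta+6+\mob(G)$. The piece
$I(\cP_G,\cQ_G)$ contains the general motion at every generic position, so it has exactly
this dimension. This proves (3).

For this piece, (\ref{stratum}) reads $\mob(G)\leq\mu(\cP,\cQ_G)+\lambda(F)$. With
(\ref{back}), this forces $\lambda(F)\leq0$ and $\mob(G)=\mu(\cP,\cQ_G)$. Together with
Theorem~\ref{lower}, this proves (1).

Finally, if a pair attains the maximum, then Theorem~\ref{lower} shows that every motion at
a generic position respects it. So the pair refines $(\cP_G,\cQ_G)$. In the optimal pair
$(\cP,\cQ_G)$ just found, $\cP$ is at least as coarse as $\cP_G$. Hence $\cP=\cP_G$, and (2)
follows.
\end{proof}

\section{Singular Positions and Assur Groups}

\subsection{Singular positions}

Part (3) of Theorem~\ref{main} covers all positions, so it also limits the singular ones.

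\begin{corollary}\label{codim}
For every linkage $G$ and every $k\geq1$, the positions with
$\mob(G,\theta)\geq\mob(G)+k$ form a set of codimension at least $k$ in $\Theta$.
\end{corollary}

\begin{proof}
If this set has codimension $c$, the part of $I$ above it has dimension at least
$\dim\Theta-c+6+\mob(G)+k$. Hence $c\geq k$.
\end{proof}

The corresponding statement for spatial bar frameworks is false. White and
Whiteley~\cite{WW} observed that $K_{4,6}$ gains two self-stresses when its four-vertex side
becomes coplanar, which is a single condition.

\subsection{Isostatic linkages and drivers}

Choose one link as the \emph{ground}, and delete its six columns from the constraint matrix.
The linkage is \emph{isostatic} if the remaining matrix is square and generically
non-singular. It is an \emph{Assur group} if, in addition, no proper sublinkage containing
the ground and at least one other link is isostatic. The next corollary makes both notions
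combinatorial.

\begin{corollary}\label{assur}
A linkage is isostatic if and only if $\sum_e\kappa(e)=6(|L|-1)$ and $\mu(\cP,\cQ)\leq0$ for
every nested pair. In that case every singular position, outside a subset of $\Theta$ of
codimension at least two, has a unique self-stress and a unique first-order motion relative
to the ground, each up to a scalar.
\end{corollary}

\begin{proof}
The first statement is Theorem~\ref{main}(1). The second is Corollary~\ref{codim} with
$k=2$, since the kernel and cokernel of a square matrix have the same dimension.
\end{proof}

A \emph{driver} controls the one parameter of a hinge, slider or screw. The next corollary
decides where a driver can be placed and what it sets in motion.

\begin{corollary}
Let $\mob(G)=1$, and let $(\cP,\cQ)$ be the coarsest nested pair with $\mu=1$. At a generic
position, a driver at a joint of type $\jt R$, $\jt P$ or $\jt H$ drives the linkage if and
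only if the ends of the joint lie in different classes of $\cP$. The links which it moves are
those outside the class of the ground in $\cP$. The links which it turns are those outside
the class of the ground in $\cQ$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}(2) the pair is $(\cP_G,\cQ_G)$. By \S2.1 the first-order motion is
tangent to a finite motion. The parameter of the joint is a local coordinate for this motion
exactly when $m_e\neq0$.
\end{proof}

\subsection{Linkages with ball joints only}

When all joints are ball joints, one partition is enough. For disjoint sets $P,P'$ of links,
let $c(P,P')$ be $0$, $3$, $5$ or $6$ according as they are joined by no joint, one joint,
two joints, or more.

\begin{corollary}[The body--pin conjecture]
If every joint of $G$ is a ball joint, then
\[
\mob(G)=\max_{\cP}\Big(6(|\cP|-1)-\sum_{\{P,P'\}\subseteq\cP}c(P,P')\Big),
\]
where the maximum is over all partitions $\cP$ of the links.
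\end{corollary}

\begin{proof}
The joints between two rigid classes impose at most $c(P,P')$ conditions, so every partition
gives a lower bound.

For the converse, write a twist as the skew form with matrix
$\big(\begin{smallmatrix}[\omega]_\times&v\\-v^T&0\end{smallmatrix}\big)$ on $\Reals^4$. A
ball joint at $p$ asks that $(p,1)$ lie in the kernel of the relative twist. This condition
is projectively invariant. A twist is a translation exactly when its form vanishes on the
plane at infinity. A non-zero twist therefore stops being a translation after a general
projective transformation, and such a transformation takes a generic position to a generic
position. Hence $\cQ_G=\cP_G$.

For this pair, $k\geq1$ joints between two classes lower $\mu$ by $3k-(k-1)=2k+1$, which is
at least $c(P,P')$. The result now follows from Theorem~\ref{main}(2).
\end{proof}

\section{Concluding comments}

\noindent{\bf Other joints.}
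The proof uses little about the individual joints. It needs the codimensions listed in the
proof of Theorem~\ref{main}, and the fact that a pivot imposes the equations of a ball joint
or a limit of them. A universal joint meets these requirements as a pivot with $\kappa=4$ and
$\kappa_0=3$. A bar meets them as a non-pivot with $\kappa=\kappa_0=1$. Both may be added to
the table in \S2.1 with no change to Theorem~\ref{main}.

\medskip\noindent{\bf Computing the mobility.}
Choose a random integer position, compute $M(\theta)$ exactly, and read off which links move
together and which turn together. If the resulting pair has $\mu=\mob(G,\theta)$, then this
number is $\mob(G)$, because $\mu\leq\mob(G)\leq\mob(G,\theta)$. By Theorem~\ref{main}(2),
equality holds outside a hypersurface of polynomial degree. So the mobility can be found,
with a certificate, in expected polynomial time. We do not have a deterministic polynomial
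algorithm for maximizing (\ref{count}).

\medskip\noindent{\bf Special geometry and multiple joints.}
Linkages which are designed with parallel or concurrent axes, or which are paradoxical like
Bennett's, lie at special positions. For them (\ref{count}) is only a lower bound on the
first-order mobility. We have also assumed that each joint connects exactly two links. Ball
joints shared by any number of links would include all bar frameworks in 3-space, and our
argument does not cover these.

\begin{thebibliography}{99}

\bibitem{AR} L.~Asimow and B.~Roth. The rigidity of graphs.
\emph{Trans. Amer. Math. Soc.} 245 (1978), 279--289.

\bibitem{Gogu} G.~Gogu. Mobility of mechanisms: a critical review.
\emph{Mech. Mach. Theory} 40 (2005), 1068--1097.

\bibitem{Haller} K.~Haller, A.~Lee-St.~John, M.~Sitharam, I.~Streinu and N.~White.
Body-and-cad geometric constraint systems. \emph{Comput. Geom.} 45 (2012), 385--405.

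\bibitem{JJV} B.~Jackson, T.~Jord\'an and S.~Vill\'anyi. Rank contributions of vertices in
rigidity matroids of clique covered graphs. arXiv:2607.26266, 2026.

\bibitem{JO} B.~Jackson and J.~C.~Owen. A characterisation of the generic rigidity of
2-dimensional point-line frameworks. \emph{J. Combin. Theory Ser. B} 119 (2016), 96--121.

\bibitem{KT} C.~Kir\'aly and S.~Tanigawa. Rigidity of body-bar-hinge frameworks. In
\emph{Handbook of Geometric Constraint Systems Principles}, CRC Press, 2018.

\bibitem{LS} A.~Lee-St.~John and J.~Sidman. Combinatorics and the rigidity of CAD systems.
\emph{Comput.-Aided Des.} 45 (2013), 473--482.

\bibitem{Lov} L.~Lov\'asz. Flats in matroids and geometric graphs. In
\emph{Combinatorial Surveys}, Academic Press, 1977, 45--86.

\bibitem{MZ} D.~Mirandola and G.~Z\'emor. Critical pairs for the product Singleton bound.
\emph{IEEE Trans. Inform. Theory} 61 (2015), 4928--4937.

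\bibitem{Muller} A.~M\"uller. Generic mobility of rigid body mechanisms.
\emph{Mech. Mach. Theory} 44 (2009), 1240--1255.

\bibitem{SSW1} B.~Servatius, O.~Shai and W.~Whiteley. Combinatorial characterization of the
Assur graphs from engineering. arXiv:0801.2525, 2008.

\bibitem{SSW2} B.~Servatius, O.~Shai and W.~Whiteley. Geometric properties of Assur graphs.
arXiv:0801.4113, 2008.

\bibitem{ShSlW} O.~Shai, A.~Sljoka and W.~Whiteley. Directed graphs, decompositions, and
spatial linkages. arXiv:1010.5552, 2010.

\bibitem{Tay84} T.-S.~Tay. Rigidity of multi-graphs I: linking rigid bodies in $n$-space.
\emph{J. Combin. Theory Ser. B} 36 (1984), 95--112.

\bibitem{Tay89} T.-S.~Tay. Linking $(n-2)$-dimensional panels in $n$-space II:
$(n-2,2)$-frameworks and body and hinge structures. \emph{Graphs Combin.} 5 (1989), 245--273.

\bibitem{WW} N.~White and W.~Whiteley. The algebraic geometry of stresses in frameworks.
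\emph{SIAM J. Algebraic Discrete Methods} 4 (1983), 481--511.

\bibitem{Wh88} W.~Whiteley. The union of matroids and the rigidity of frameworks.
\emph{SIAM J. Discrete Math.} 1 (1988), 237--255.

\end{thebibliography}

\end{document}
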